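\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\PoM}{\mathcal{P}^1\mathcal{M}}
\newcommand{\QoM}{\mathcal{Q}^1\mathcal{M}}
\newcommand{\ub}{\bar u}
\DeclareMathOperator{\hol}{hol}
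\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Orbit closures of the horocycle and earthquake flows in genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the orbit closures of the horocycle flow on the stratum $\cH(2)$. In particular, every orbit without horizontal saddle connections is dense either in the stratum or in a closed $\SL_2\RR$-orbit. It follows that if a lamination cuts a genus two surface into a regular ideal hexagon, then its earthquake orbit is dense among all such pairs unless it comes from a Veech surface. In $\cH(1,1)$, where fractal orbit closures exist, we prove that an orbit with a recurrent backward geodesic is dense or consists of eigenforms. The proofs rest on a density criterion which also applies to maximal laminations in genus two and to a component of the minimal stratum in every genus.
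\end{abstract}

\maketitle

\section{Main results}

\subsection{Orbit closures in $\cH(2)$}
Mirzakhani showed that Thurston's earthquake flow is measurably conjugate to the Teichm\"uller horocycle flow \cite{Mir}. Calderon and Farre extended her map to a bijection
\[\cO:\PoM_g\to\QoM_g\]
from unit-length measured laminations on hyperbolic surfaces to unit-area quadratic differentials \cite{CF1}. Every earthquake orbit therefore corresponds to a horocycle orbit. The natural next question is whether individual orbits can be described, as Ratner described those of unipotent flows on homogeneous spaces \cite{Rat}.

Write $G=\SL_2\RR$ and
\[g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
\ub_r=\begin{pmatrix}1&0\\r&1\end{pmatrix}.\]
Let $U=\{u_s\}$ be the horocycle flow and let $P=\{g_tu_s\}$. Orbit closures for $G$ were classified in genus two by McMullen \cite{McM}. In every genus, orbit closures for $P$ and $G$ are affine \cite{EM,EMM}. For $U$, classifications have been available on special subloci: branched covers of Veech surfaces \cite{EMW}, eigenform loci \cite{CW,BSW}, and horizontally periodic surfaces \cite{SW}.

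Whole strata behave less well. Chaika, Smillie, and Weiss found a $U$-orbit closure of non-integer Hausdorff dimension in $\cH(1,1)$ \cite{CSW}. Chaika, Khalil, and Smillie found orbits in $\cH(2)$ that do not equidistribute for any measure \cite{CKS}. See \cite{ChW} for a survey.

Our main theorem is that the topological part of Ratner's theory nevertheless survives in $\cH(2)$. The \emph{horizontal data} of a translation surface consist of the ribbon graph formed by its oriented horizontal separatrices, the lengths of its horizontal saddle connections, and the areas of the pieces into which these saddle connections cut the surface. These data are constant along $U$-orbits.

\begin{maintheorem}\label{A}
Let $q\in\cH(2)$.
\begin{enumerate}
\item If $q$ is horizontally periodic, then $\overline{Uq}$ is a circle or a two-dimensional torus.
\item If $q$ is a Veech surface and is not horizontally periodic, then $\overline{Uq}=Gq$.
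\item In every other case, $\overline{Uq}$ is the closure of the set of all surfaces with the same horizontal data as $q$.
\end{enumerate}
In particular, if $q$ has no horizontal saddle connection and is not a Veech surface, then $Uq$ is dense in $\cH(2)$.
\end{maintheorem}

To our knowledge, this is the first classification of horocycle orbit closures on an entire stratum of genus at least two. Items (1) and (2) are well known, and (3) follows from homogeneous dynamics when there are two horizontal saddle connections. The new cases are those with one saddle connection or none.

\subsection{Eigenforms and tremors}
Call $q$ \emph{recurrent} if $g_{-t}q$ returns to some compact subset of its stratum at arbitrarily large times $t$. The examples of \cite{CSW} are tremors along foliations that are not uniquely ergodic, so they are not recurrent. We show that no new orbit closures arise from recurrent surfaces.

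\begin{maintheorem}\label{B}
Let $q$ be a recurrent surface in $\cH(2)$ or $\cH(1,1)$. Then $Uq$ is dense in its stratum if and only if $q$ is not an eigenform.
\end{maintheorem}

The horocycle orbit closures of eigenforms were determined by Bainbridge, Smillie, and Weiss \cite{BSW}. Theorem \ref{B} thus completes the description of $\overline{Uq}$ for all recurrent Abelian differentials of genus two. For related recent work on the real Rel flow, see \cite{Rel}.

\subsection{Dense earthquake paths}
Let $\PoM_2^{\mathrm{reg}}(4)$ be the set of pairs $(X,\lambda)$ for which $\lambda$ cuts the genus two surface $X$ into a regular ideal hexagon. The map $\cO$ takes this locus to the surfaces in $\cH(2)$ with no horizontal saddle connection \cite{CF1}.

\begin{corollary}\label{cor:hex}
For every $(X,\lambda)\in\PoM_2^{\mathrm{reg}}(4)$, either the earthquake orbit of $(X,\lambda)$ is dense in $\PoM_2^{\mathrm{reg}}(4)$, or $\cO(X,\lambda)$ is a Veech surface.
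\end{corollary}

Both theorems above depend on a criterion for density. For a closed $U$-invariant subset $Y$ of a stratum, define its \emph{backward limit set} by
\[Z(Y)=\bigcap_{T>0}\ \overline{\bigcup_{t\ge T}g_{-t}Y}.\]

\begin{maintheorem}\label{C}
Let $\cQ$ be $\cH(2)$, $\cH(1,1)$, the principal stratum $\cQ(1,1,1,1)$ of quadratic differentials in genus two, or $\cH^{\mathrm{odd}}(2g-2)$ with $g\ge3$. If $Y\subset\cQ$ is closed and $U$-invariant and $Z(Y)=\cQ$, then $Y=\cQ$.
\end{maintheorem}

The closest earlier statements that we know concern forward translates of a fixed invariant measure or torus. Forni proved equidistribution outside a set of times of density zero \cite{For2}; see also \cite{CF3}. Chaika and Khalil proved density at all large times for the twist tori of certain Veech surfaces \cite{CK}. In Theorem \ref{C} we cannot discard any times, since the conclusion concerns the single set $Y$.

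Ergodicity gives a dense earthquake orbit for almost every pair $(X,\lambda)$. In genus two, Theorem \ref{C} removes the exceptional set of surfaces.

\begin{corollary}\label{cor:max}
For Thurston-almost every measured lamination $\lambda$ in genus two and for \emph{every} hyperbolic structure $X$, the earthquake orbit of $(X,\lambda/\ell_X(\lambda))$ is dense in $\PoM_2$.
\end{corollary}

\section{About the proof}

We first transfer the flat statements to the earthquake flow.

\begin{proof}[Proof of Corollaries \ref{cor:hex} and \ref{cor:max}]
The restriction of $\cO^{-1}$ to a stratum is continuous at every differential without horizontal saddle connections \cite[Theorem 15.6]{CF2}. A dense horocycle orbit of such differentials therefore pulls back to an earthquake orbit that is dense in the corresponding regular locus. Corollary \ref{cor:hex} now follows from Theorem \ref{A}.

Almost every $\lambda$ is maximal and uniquely ergodic, and is projectively the horizontal foliation of a differential with dense backward geodesic orbit. Backward rays with this foliation are asymptotic to one another \cite{Mas}. A differential depends continuously on its Riemann surface and its horizontal foliation, so all of these rays are dense. Theorem \ref{C} then shows that every unit-area differential with this projective foliation has a dense horocycle orbit. Since maximal laminations are dense, Corollary \ref{cor:max} follows.
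\end{proof}

\para{From the limit set back to the orbit}
The set $Z(Y)$ is $P$-invariant, so it is understood by \cite{EMM}. To return from $Z(Y)$ to $Y$ we use the Bruhat decomposition in the form
\begin{equation}\label{bruhat}
g_{\log r}\,u_{1/r}=J_r\,\ub_r,\qquad
J_r=\begin{pmatrix}0&1\\-1&1/r\end{pmatrix}\xrightarrow[r\to\infty]{}J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\end{equation}
The left side lies in $P$. The right side is, up to a bounded matrix, a long motion along the \emph{opposite} horocycle. Since each $g_{-t}Y$ is $U$-invariant, $x\in g_{-t}Y$ implies $J_r\ub_rx\in g_{\log r-t}Y$. Taking limits proves the following.

\begin{lemma}\label{lem:opp}
Suppose that $x_n\in g_{-t_n}Y$, that $r_n\to\infty$, and that $\ub_{r_n}x_n\to y$.
\begin{enumerate}
\item If $t_n-\log r_n\to\tau\in\RR$, then $g_\tau Jy\in Y$.
\item If $t_n-\log r_n\to\infty$, then $Jy\in Z(Y)$.
\end{enumerate}
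\end{lemma}

A small horocycle motion makes a nearly vertical slit exactly vertical. If the slit splits the surface into tori and cylinders, the opposite horocycle flow is then homogeneous, and its recurrence produces an entire $P$-orbit inside $Y$. The idea of applying Ratner's theory to such splittings is McMullen's \cite{McM}.

\para{Drifting away from eigenforms}
If $Y$ is a proper subset of $\cH(2)$ or $\cH(1,1)$, then $Z(Y)$ consists of eigenforms. Twisting in cylinders makes a displacement from an eigenform locus grow quadratically along the opposite horocycle. By the second part of Lemma \ref{lem:opp}, the displacement at time $-t$ must then be $O(e^{-2t})$, which is too small for a recurrent geodesic unless it vanishes. This argument is modeled on the linearization technique of Dani and Margulis \cite{DM}. Transverse growth near invariant loci is also central to \cite{CSW,CKS,CK}.

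\section{Outline of the paper}
Section \ref{sec:back} states the results that we use. We prove Theorem \ref{C} in Section \ref{sec:split} and Theorem \ref{B} in Section \ref{sec:eigen}. In Section \ref{sec:none} we show that, in $\cH(2)$, a surface with no horizontal saddle connection and a non-dense orbit is recurrent. Section \ref{sec:some} treats horizontal saddle connections and completes the proof of Theorem \ref{A}.

\section{Strata and their dynamics}\label{sec:back}

Strata consist of unit-area surfaces unless we explicitly allow rescaling. For local arguments we lift to marked surfaces, so orbifold points play no role.

\para{Period coordinates}
Let $x$ be a translation surface of any area, with zero set $\Sigma$, and let $\xi\in H^1(S,\Sigma;\RR^2)$. We write $\xi=(\Re\xi,\Im\xi)$. We denote by $x+\xi$ the endpoint of the straight path in period coordinates that starts at $x$ and has displacement $\xi$, when this path exists. The group $G$ maps straight paths to straight paths, so $g(x+\xi)=gx+g\xi$ for every $g\in G$. The norm
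\[\|\xi\|_x=\sup_\gamma\frac{|\xi(\gamma)|}{|\hol_x(\gamma)|},\]
where $\gamma$ ranges over saddle connections, varies continuously with $x$ \cite{AGY}. By its definition,
\begin{equation}\label{growth}
\|g\xi\|_{gx}\le\|g\|^2\,\|\xi\|_x.
\end{equation}

\para{Rigidity and recurrence}
The next two theorems hold in all strata of Abelian or quadratic differentials.

\begin{theorem}[{\cite[Theorems 2.1 and 2.2]{EMM}}]\label{thm:EMM}
For every $x$, the set $\overline{Px}=\overline{Gx}$ is an affine invariant submanifold. Every closed $P$-invariant set is a finite union of affine invariant submanifolds.
\end{theorem}

\begin{theorem}[Minsky--Weiss \cite{MiW}]\label{thm:MW}
For every compact set $K$ there is a compact set $K'$ such that, for all $x\in K$ and $R>0$, at least three quarters of the times $s\in[0,R]$ satisfy $u_sx\in K'$. The same holds for $\ub_s$. Moreover, there is a compact set $K_0$ that meets every $U$-orbit without horizontal saddle connections.
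\end{theorem}

We also need the uniform version of Ratner's equidistribution theorem.

\begin{theorem}[Dani--Margulis \cite{DM}]\label{thm:DM}
Let $\cX$ be the quotient of a connected Lie group by a lattice, and let $\phi^n\to\phi$ be $\mathrm{Ad}$-unipotent one-parameter subgroups. Suppose that $\zeta_n\to\zeta$ in $\cX$ and that the forward $\phi$-orbit of $\zeta$ equidistributes for Haar measure. Then for any $R_n\to\infty$, the segments $\{\phi^n_r\zeta_n:0\le r\le R_n\}$ equidistribute for Haar measure.
\end{theorem}

\para{The Hodge norm}
For a unit-area translation surface $x=(X,\omega)$, set $L(x)=\langle\Re\omega,\Im\omega\rangle\subset H^1(S;\RR)$. The classes $\Re\omega$ and $\Im\omega$ are orthonormal for the Hodge norm $|\cdot|_x$, and the symplectic complement $L(x)^\perp$ is also the Hodge-orthogonal complement. Forni \cite[\S2]{For1} proved that
\begin{equation}\label{forni}
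\Big|\frac{d}{dt}\log|\beta|_{g_tx}\Big|\le
\begin{cases}1&\text{for all nonzero }\beta\in H^1(S;\RR),\\
\Theta(g_tx)&\text{for all nonzero }\beta\in L(x)^\perp,\end{cases}
\end{equation}
where $\Theta$ is a continuous function on the stratum with $\Theta<1$.

\para{Eigenforms}
A genus two translation surface $x$ is an \emph{eigenform} if some non-scalar endomorphism $T$ of $H^1(S;\ZZ)$, self-adjoint for the intersection form, acts on $L(x)$ as a scalar. It then acts on $L(x)^\perp$ as a different scalar. We use the following facts from \cite{McM,Cal}.
\begin{itemize}
\item[(E1)] Eigenforms are partitioned into closed $G$-invariant loci $\cE_D\subset\cH(2)\cup\cH(1,1)$. Near $x\in\cE_D$, a surface is a rescaling of a point of $\cE_D$ exactly when its absolute period class lies in $L(x)\otimes\RR^2$.
\item[(E2)] A proper $G$-orbit closure in either stratum is a closed orbit or a locus $\cE_D\cap\cH(1,1)$. Every closed orbit consists of eigenforms, and every $\cE_D$ contains a closed orbit. Every eigenform in $\cH(2)$ is a Veech surface.
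\item[(E3)] An eigenform is a union of cylinders in any direction that contains a cylinder.
\end{itemize}
For fixed $D$, the ratios of the circumferences of parallel cylinders take only finitely many values, by the cylinder finiteness theorem of \cite{MWr}.

\section{Splittings and density}\label{sec:split}

Each of the strata in Theorem \ref{C} contains an open set of surfaces assembled from homogeneous pieces along parallel slits.

\begin{construction}\label{con}
Fix a vector $w\ne0$. A \emph{slit torus} is a torus $\RR^2/\Lambda$ cut open along an embedded segment with holonomy $w$.
\begin{itemize}
\item Arrange $g-1$ slit tori and one cylinder with circumference vector $w$ in a cycle, and glue each piece to the next along a copy of $w$. The result lies in $\cH(2g-2)$.
\item Glue two slit tori to each other crosswise. The result lies in $\cH(1,1)$.
\item Join two slit tori by a cylinder with circumference vector $2w$. The result lies in $\cQ(1,1,1,1)$.
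\end{itemize}
We call these surfaces \emph{split}.
\end{construction}

The vector $w$, bases for the lattices, and a vector crossing the cylinder give $2g$, $5$, and $6$ complex parameters, respectively. These parameters are periods, and their number equals the dimension of the stratum when rescaling is allowed. They therefore give local coordinates, and being split is an open condition.

In the first construction, use the lattice bases, the core of the cylinder, and a curve running once around the cycle as a symplectic basis. The spin parity \cite{KZ} is then $(g-1)+g$, which is odd. For $g\ge3$ the surface is not in the hyperelliptic component, because the hyperelliptic involution would have to preserve each piece and reverse their cyclic order. So it lies in $\cH^{\mathrm{odd}}(2g-2)$.

Now suppose that $w$ is vertical. The surface is specified by $|w|$, the areas of the pieces, and a point
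\[\zeta\in\cX=(\SL_2\RR/\SL_2\ZZ)^m\times(\RR/\ZZ)^k\]
recording the shapes of the $m$ lattices and the twists of the $k\le1$ cylinders. The flow $\ub_r$ fixes $w$ and the areas. On $\cX$ it acts by $\ub_r$ in each lattice factor, and it rotates the circle factor at a speed equal to the modulus of the cylinder. This flow is $\mathrm{Ad}$-unipotent. It is also ergodic, being the product of a mixing flow and at most one circle rotation.

\begin{proof}[Proof of Theorem \ref{C}]
Choose a vertically split surface $x$ whose $G$-orbit is dense in $\cQ$ and whose parameter $\zeta$ has an equidistributed forward orbit in $\cX$. Almost every vertically split surface has both properties, by the ergodicity of Masur--Veech measure and Fubini's theorem.

Since $x\in Z(Y)$, there are $t_n\to\infty$ and $x_n\in g_{-t_n}Y$ with $x_n\to x$. For large $n$, the surface $x_n$ is split along a nearly vertical vector. After replacing $x_n$ by $u_{s_n}x_n$ for suitable $s_n\to0$, we may assume that this vector is exactly vertical.

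Fix $\tau\in\RR$. By Theorem \ref{thm:DM}, for each $\eta>0$ the parameters of the surfaces
\[\ub_rx_n,\qquad e^{t_n-\tau-\eta}\le r\le e^{t_n-\tau},\]
equidistribute in $\cX$ as $n\to\infty$. In particular, they come arbitrarily close to $\zeta$. Letting $\eta$ tend slowly to zero, we find $r_n$ with $t_n-\log r_n\to\tau$ and $\ub_{r_n}x_n\to x$. Lemma \ref{lem:opp} gives $g_\tau Jx\in Y$.

Since $\tau$ was arbitrary and $Y$ is $U$-invariant, $Y$ contains $PJx$. By Theorem \ref{thm:EMM}, it contains $\overline{GJx}=\cQ$.
\end{proof}

\section{The rate of approach to an eigenform locus}\label{sec:eigen}

In this section $\cQ$ is $\cH(2)$ or $\cH(1,1)$. We first show that every deformation normal to an eigenform locus changes the direction of some cylinder.

\begin{lemma}\label{lem:span}
Let $x$ be an eigenform and let $v\in L(x)^\perp\otimes\RR^2$ be nonzero. Then $x$ has a non-horizontal cylinder whose core $c$ satisfies $\hol_x(c)\wedge v(c)\ne0$.
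\end{lemma}

\begin{proof}
Let $B\subset\cE_D$ be the set of $x$ for which there are a nonzero $v\in L(x)^\perp\otimes\RR^2$ and a unit vector $\theta$ such that $\hol_x(c)\wedge v(c)=0$ for every cylinder not parallel to $\theta$. We show that $B$ is empty. It is $G$-invariant, and it is closed because cylinders persist under perturbation. By (E2), if $B$ is nonempty then it contains a Veech surface $x$.

Write $H_1(S;\RR)=V\oplus V'$, where $V'$ is the kernel of $\hol_x$ and $V$ is its symplectic complement. The class $v$ vanishes on $V$. The affine group of $x$ acts through a subgroup $\Gamma$ of $\SL(V)\times\SL(V')$, and we claim that $\Gamma$ is Zariski dense.

Every genus two translation surface is a connected sum of two tori \cite[\S7]{McM}. On $x$ the direction of the slit is periodic, so it contains two cylinders with linearly independent cores. The affine multitwist in this direction acts on homology as the identity plus a map of rank two. Hence it is a nontrivial unipotent on both $V$ and $V'$. The action on $V'$ is semisimple by Deligne's theorem (see \cite{Mol}), so its image is Zariski dense in $\SL(V')$. The image in $\SL(V)$ is a lattice. If $\Gamma$ were not dense in the product, the Lie algebra of its Zariski closure would be the graph of an isomorphism. The Lyapunov exponents of $V'$ would then equal those of $V$, contradicting \eqref{forni}. This proves the claim.

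The two cores above are independent and have intersection number zero, so they do not both lie in $V$. Let $c$ be one whose component $c'$ in $V'$ is nonzero. Affine maps take cylinders to cylinders, so the polynomial
\[(f,f')\longmapsto\big(\hol_x(f(c-c'))\wedge\theta\big)\,\big(\hol_x(f(c-c'))\wedge v(f'c')\big)\]
vanishes on $\Gamma$. It therefore vanishes on $\SL(V)\times\SL(V')$, which forces $v=0$.
\end{proof}

\begin{proposition}\label{prop:rate}
Let $Y\subsetneq\cQ$ be closed and $U$-invariant. Suppose that $t_n\to\infty$ and that $x_n\in g_{-t_n}Y$ converges to $x\in\cQ$. Then $x$ is an eigenform. Moreover, in a period chart at $x$, the component $v_n\in L(x)^\perp\otimes\RR^2$ of the absolute period class of $x_n$ satisfies
\[|v_n|=O(e^{-2t_n}).\]
\end{proposition}

\begin{proof}
The set $Z(Y)$ is closed and $P$-invariant, and it is proper by Theorem \ref{C}. By Theorem \ref{thm:EMM} and (E2), it is contained in a finite union $\cE$ of eigenform loci. In particular $x\in\cE$.

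Set $\delta_n=|v_n|$, so that $\delta_n\to0$. Suppose toward a contradiction that $\delta_ne^{2t_n}\to\infty$ along a subsequence. Use a fixed linear section to lift $v_n$ to a relative class $\xi_n$, and write $x_n=p_n+\xi_n$. By (E1), $p_n$ is a rescaling of a point of $\cE$, and $p_n\to x$.

We may assume that $v_n/\delta_n$ converges. Apply Lemma \ref{lem:span} to the limit to obtain a cylinder with core $c$. After applying a convergent sequence of elements of $U$ to all of the data, we may assume that this cylinder is vertical on every $p_n$. Then
\begin{equation}\label{tilt}
|\Re v_n(c)|\ge\kappa\delta_n
\end{equation}
for some $\kappa>0$ and all large $n$. By (E3), $p_n$ is a union of at most three vertical cylinders. Denote their cores by $c_i$, with $c_1=c$, and their moduli (width over circumference) by $m_i$. These depend on $n$. The circumferences are bounded above and below, so the classes $c_i$ range over a finite set and the $m_i$ are bounded above. Also, $m_1$ is bounded below.

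\para{The displacement must tend to zero}
Fix a small $\eta>0$ and put $R_n=\sqrt{\eta/\delta_n}$. Then $R_n\to\infty$ and $t_n-\log R_n\to\infty$. By Theorem \ref{thm:MW}, there is $r_n\in[R_n,2R_n]$ such that $\ub_{r_n}p_n$ lies in a compact set that does not depend on $n$ or $\eta$. By \eqref{growth},
\[\ub_{r_n}x_n=\ub_{r_n}p_n+\ub_{r_n}\xi_n,\qquad\|\ub_{r_n}\xi_n\|_{\ub_{r_n}p_n}\le C\eta,\]
with $C$ independent of $n$ and $\eta$. Change markings and pass to a subsequence so that $\ub_{r_n}p_n\to p'\in\cE$ and $\ub_{r_n}\xi_n\to\xi'$. The absolute part of $\xi'$ lies in $L(p')^\perp\otimes\RR^2$.

If $\eta$ is small enough in terms of the compact set, then $p'+\xi'$ is defined and lies in a neighborhood of $p'$ where (E1) describes $\cE$. Lemma \ref{lem:opp} gives $p'+\xi'\in J^{-1}Z(Y)\subset\cE$. So the absolute part of $\xi'$ also lies in $L(p')\otimes\RR^2$, and must vanish. Consequently,
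\begin{equation}\label{vanish}
(\ub_{r_n}v_n)(\alpha_n)\to0
\end{equation}
for every sequence of closed curves $\alpha_n$ of bounded length on $\ub_{r_n}p_n$.

\para{Twisting keeps the displacement away from zero}
Consider the homology class
\[F_n=\sum_im_i\,\Re v_n(c_i)\,c_i.\]
By \eqref{tilt}, we have $\Re v_n(F_n)=\sum_im_i(\Re v_n(c_i))^2\ge m_1\kappa^2\delta_n^2$. Thus $F_n/\delta_n$ is bounded away from zero. After passing to a further subsequence, there are a fixed closed curve $\alpha$ and a constant $\kappa'>0$ with $|\langle\alpha,F_n\rangle|\ge\kappa'\delta_n$.

The matrix $\ub_{r_n}$ twists the $i$th cylinder of $p_n$ by $r_nm_i$ turns. Undoing the whole turns by Dehn twists, we obtain from $\alpha$ a curve of bounded length on $\ub_{r_n}p_n$. With the appropriate sign convention for the intersection form, its homology class is
\[\alpha_n=\alpha+\sum_i\lfloor r_nm_i\rfloor\langle\alpha,c_i\rangle c_i.\]
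Therefore
\[\Im(\ub_{r_n}v_n)(\alpha_n)=r_n\Re v_n(\alpha_n)+\Im v_n(\alpha_n)=r_n^2\langle\alpha,F_n\rangle+O(r_n\delta_n).\]
The main term has absolute value at least $\kappa'\eta$, while $r_n\delta_n\to0$. This contradicts \eqref{vanish}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The orbit of an eigenform lies in a proper closed set. Conversely, suppose that $q=(X,\omega)$ is recurrent and that $\overline{Uq}\ne\cQ$. Choose $t_n\to\infty$ so that $x_n=g_{-t_n}q$ converges to some $x$. By Proposition \ref{prop:rate}, $x$ is an eigenform. Let $T$ be a corresponding endomorphism.

Transport $L(x)$ and $T$ to $x_n$ in a chart, and then along the geodesic to $q$. This gives planes $L_n$ and integral self-adjoint endomorphisms $T_n$, all with the same two eigenvalues, whose eigenspaces are $L_n$ and $L_n^\perp$. Let $w_n$ be the component of $[\omega]$ in $L_n^\perp\otimes\RR^2$. The corresponding component for $x_n$ is $g_{-t_n}w_n$, so Proposition \ref{prop:rate} says that
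\[|\Re w_n|_{x_n}=O(e^{-t_n}),\qquad|\Im w_n|_{x_n}=O(e^{-3t_n}).\]
By \eqref{forni}, $\Im w_n\to0$.

The class $\Re w_n$ is symplectically orthogonal both to itself and to $\Re\omega-\Re w_n\in L_n$, hence to $\Re\omega$. We may therefore write $\Re w_n=a_n\Re\omega+\beta_n$ with $\beta_n\in L(q)^\perp$. The two terms are Hodge-orthogonal at $x_n$, and $|\Re\omega|_{x_n}=e^{t_n}$. It follows that $a_n\to0$ and $|\beta_n|_{x_n}=O(e^{-t_n})$. Applying \eqref{forni} again gives
\[|\beta_n|_q\le C\exp\Big(-\int_0^{t_n}\big(1-\Theta(g_{-t}q)\big)\,dt\Big).\]
A recurrent geodesic spends infinite time in some compact set, so the right side tends to zero.

We have shown that $w_n\to0$. Hence $L_n\to L(q)$ and $L_n^\perp\to L(q)^\perp$, and so the $T_n$ converge. Their limit is integral, self-adjoint, and non-scalar, and it acts on $L(q)$ as a scalar. Thus $q$ is an eigenform.
\end{proof}

\section{Orbits without saddle connections}\label{sec:none}

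In $\cH(2)$, every proper affine invariant submanifold is a closed orbit. The thick part of the Teichm\"uller disk of a Veech surface is connected, and this lets us drop the recurrence hypothesis.

\begin{proposition}\label{prop:none}
If $q\in\cH(2)$ has no horizontal saddle connection and $Uq$ is not dense, then $q$ is a Veech surface.
\end{proposition}

\begin{proof}
By Theorem \ref{B} and (E2), it suffices to show that $q$ is recurrent. Let $Y=\overline{Uq}$. Theorems \ref{C} and \ref{thm:EMM} and (E2) show that $Z(Y)$ is a finite union of closed orbits. By Theorem \ref{thm:MW}, there are points $x_n\in K_0\cap g_{-n}Uq$. Along a subsequence they converge to a point $x\in Z(Y)$.

Choose open horoball neighborhoods of the cusps of the Teichm\"uller curve of $x$, and lift them to $Gx$. Take them so small that their closures are pairwise disjoint and miss $K_0$. Their complement $K\subset Gx$ is compact and contains $x$ in its interior. Let $K^*$ and $(\partial K)^*$ be the sets of rescalings of points of $K$ and $\partial K$ with area in $[1/2,2]$.

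In $\cH(2)$, absolute and relative cohomology agree. Call $v$ \emph{normal at $p$} if $v\in L(p)^\perp\otimes\RR^2$. By (E1) and compactness, there is $\epsilon>0$ such that the following hold for all $p\in K^*$ and all normal $v$ with $\|v\|_p\le\epsilon$:
\begin{enumerate}
\item the surface $p+v$ is defined, and these surfaces form a compact set;
\item if $\|v\|_p=\epsilon$, then $p+v\notin Z(Y)$;
\item if $p\in(\partial K)^*$, then $p+v\notin K_0$.
\end{enumerate}
The surfaces in (2) form a compact set disjoint from $Z(Y)$. So there is $t_0$ such that none of them lies in $g_{-t}Y$ for any $t>t_0$.

Fix $n>t_0$ so large that $x_n=p_n+v_n$, with $p_n\in K^*$ and $v_n$ normal of norm less than $\epsilon$. Applying the element of $P$ that takes $x_n$ to $q$, we obtain a decomposition $q=p+v$. Then $gq=gp+gv$ for every $g$, and $gv$ is normal at $gp$. Consider
\[\Omega=\{g=g_{-t}u_s:\ t>t_0,\ gp\in K^*\}.\]
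Identify $g_{-t}u_s$ with the point $-s+ie^{2t}$ of the upper half-plane. Then $\Omega$ is obtained from the region above a horizontal line by removing a locally finite family of open horoballs with disjoint closures. It is connected: join two of its points by a Euclidean segment, and go around each horoball that the segment meets along the part of its boundary lying above the line.

The continuous function $g\mapsto\|gv\|_{gp}$ never equals $\epsilon$ on $\Omega$, and it is less than $\epsilon$ at one point. It is therefore less than $\epsilon$ on all of $\Omega$.

Suppose that one of the horoballs is based at infinity. Its boundary is a horizontal line $t=t_1$ contained in $\Omega$, along which $gp\in(\partial K)^*$. By (3), the entire $U$-orbit of $g_{-t_1}q$ misses $K_0$, contrary to Theorem \ref{thm:MW}.

So all of the horoballs are bounded. The vertical ray $s=0$ then meets $\Omega$ at arbitrarily large times $t$. At these times $g_{-t}q$ lies in the compact set from (1), so $q$ is recurrent.
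\end{proof}

\section{Orbits with saddle connections}\label{sec:some}

A surface in $\cH(2)$ has three outgoing horizontal separatrices, and it is horizontally periodic exactly when all three are saddle connections. The hyperelliptic involution rotates the cone point by $3\pi$. A saddle connection that it preserves therefore divides the cone angle into two angles of $3\pi$; we call such a saddle connection \emph{symmetric}. Any other saddle connection, together with its image, separates a cylinder from a slit torus \cite[\S7]{McM}.

There is only one horizontal diagram with two cylinders. Its circumferences are $a$ and $a+\ell$, where $\ell$ is the length of its unique symmetric saddle connection. Let $\mathbb T(\ell,a,A)$ be the set of such surfaces in which the shorter cylinder has area $A$. It is a torus, parametrized by the two twists.

\subsection{One saddle connection}
Suppose that $q$ has exactly one horizontal saddle connection $\gamma$, of length $\ell$. Then $\gamma$ is symmetric, there is no horizontal cylinder, and the horizontal flow is minimal. Cutting along $\gamma$ gives a torus with two boundary circles, each of which has one corner of angle $3\pi$. Each corner meets one incoming and one outgoing infinite separatrix. Collapsing the two circles to points therefore gives a nonsingular measured foliation of a torus.

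\begin{lemma}\label{lem:two}
There is $\kappa>0$ such that $q$ has a sequence of pairs of cylinders with the following properties. The two cores in each pair are disjoint from each other and from $\gamma$. Both areas are at least $\kappa$. The holonomies of the cores are $w_n$ and $w_n+(\ell,0)$, where $0\ne\Im w_n\to0$.
\end{lemma}

\begin{proof}
By a theorem of Vorobets \cite{Vor}, there is $C$ such that every surface in $\cH(2)$ has a cylinder of circumference at most $C$ and area at least $1/C$. Apply this to $g_{-t}q$ for large $t$. The cylinder is too wide for $\gamma$ to cross it, and its core $c$ has vertical holonomy $b\in(0,Ce^{-t}]$ on $q$. Apply an element of $P$ to $q$ so that $c$ becomes vertical of length one. The length of $\gamma$ is now $\epsilon=b\ell$, which is as small as we like. It suffices to find two cylinders on this surface whose areas are bounded below, whose cores are disjoint from each other and from $\gamma$, and whose holonomies differ by $(\epsilon,0)$ and have vertical component at most one.

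Parametrize $c$ by $z\in\RR/\ZZ$. The two infinite incoming separatrices last meet $c$ at points $z_1\ne z_2$, and they reach the zero after further distances $x_1$ and $x_2$. Of two leaves on opposite sides of such a separatrix, exactly one runs along $\gamma$, and afterwards they continue side by side. Thus the first return map to $c$ is a rotation $z\mapsto z+\alpha$. The return time is $r+\epsilon'$ on the arc $(z_1,z_2)$ and $r$ on its complement, where $\epsilon'=\pm\epsilon$ and $r=1+O(\epsilon)$. Choose the labels so that the arc has length $d\le1/2$.

Suppose first that $|x_1-x_2|\ge1/10$. Take a vertical line whose horizontal distance from $c$ is between $x_1$ and $x_2$, and is not within $O(\epsilon)$ of either. It crosses one of the two singular leaves before the zero and the other after the zero. After one turn it therefore comes back displaced by $\pm\epsilon$. This gives a cylinder with holonomy $(\pm\epsilon,1)$ and area at least $1/10-O(\epsilon)$. Together with the cylinder of $c$, it forms the required pair.

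Now suppose that $|x_1-x_2|<1/10$. By Bertrand's postulate there is an integer $k$, either prime or equal to one, with $1/4\le kd\le1/2$. Choose $j$ coprime to $k$ with $|j-k\alpha|\le1$, and consider the slopes
\[\theta=\frac{j-k\alpha}{kr},\qquad\theta'=\frac{j-k\alpha}{kr+\epsilon'}.\]
They are $O(1/k)$ and differ by $O(\epsilon/k^2)$. The arc $I=(z_1-\theta x_1,\,z_2-\theta x_2)$ satisfies
\[1/8\le k|I|\le5/8.\]
Take a line of slope $\theta$ or $\theta'$ that leaves $c$ at a point $z$ not within $O(\epsilon/k)$ of $\partial I$. It misses $\gamma$, and it returns to $c$ after horizontal distance $r+\epsilon'$ if $z\in I$ and after horizontal distance $r$ otherwise.

Every orbit of the rotation by $j/k$ meets $I$ at most once. Discard the orbits that pass within $O(\epsilon/k)$ of $\partial I$; they have total measure $O(\epsilon)$. Since $\alpha+\theta r=j/k$, each remaining orbit that misses $I$ is traced by a closed geodesic of slope $\theta$. Each remaining orbit that meets $I$ is followed to within $O(\epsilon/k)$ by a geodesic of slope $\theta'$, which closes up because $k\alpha+\theta'(kr+\epsilon')=j$. These two families fill disjoint cylinders of areas $1-k|I|+O(\epsilon)$ and $k|I|+O(\epsilon)$. Their holonomies are $(kr,j-k\alpha)$ and $(kr+\epsilon',j-k\alpha)$, as required.
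\end{proof}

\begin{lemma}\label{lem:tori}
There is $A\in(0,1)$ such that $\overline{Uq}\supset\mathbb T(\ell,a,A)$ for every $a>0$.
\end{lemma}

\begin{proof}
Enlarge the cylinders of Lemma \ref{lem:two} to maximal ones. Their cores and $\gamma$ are disjoint, nonseparating, and pairwise non-homologous, so they cut $q$ into two pairs of pants. Each pair of pants contains one corner of angle $3\pi$. The boundaries of both cylinders pass through this corner, and each passage takes up an angle of $\pi$. There cannot be three passages, since the cylinders are not horizontal. The rest of each pair of pants is therefore a triangle with sides $\gamma$, $w_n$, and $w_n+(\ell,0)$.

The two triangles have total area $\ell|\Im w_n|\to0$. After passing to a subsequence, the areas of the cylinders with holonomies $w_n$ and $w_n+(\ell,0)$ converge to $A$ and $1-A$ for some $A\in(0,1)$.

Given $a>0$, choose $s_n$ with $\Re(u_{s_n}w_n)=a$. On $u_{s_n}q$ the widths of the two cylinders are bounded below. So are the sides and diagonals of the parallelogram formed by the two triangles. Hence these surfaces have no short saddle connections, and they subconverge to a point of $\mathbb T(\ell,a,A)$.

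On this torus $U$ acts as the linear flow with frequencies $A/a^2$ and $(1-A)/(a+\ell)^2$. Their ratio is irrational for all but countably many $a$. For those $a$ with irrational ratio, $\overline{Uq}$ contains the whole torus. Taking closures gives the remaining values of $a$.
\end{proof}

\begin{proposition}\label{prop:one}
The set $\overline{Uq}$ contains every surface $y\in\cH(2)$ that has exactly one horizontal saddle connection, of length $\ell$.
\end{proposition}

\begin{proof}
We approximate $y$ by points of the tori in Lemma \ref{lem:tori}. Call its horizontal saddle connection $\gamma$. Extend $\gamma$ to a basis $\gamma,\gamma^*,\alpha_1,\alpha_2$ of integral homology, with $\gamma^*$ crossing $\gamma$ once and the $\alpha_i$ disjoint from $\gamma$.

We perturb only the imaginary periods of $\alpha_1$, $\alpha_2$, and $\gamma^*$. An arbitrarily small perturbation makes the first two generate a group $h\ZZ$, with $h>0$ as small as we like. Then let the imaginary period of $\gamma^*$ range over a component of $\RR\setminus h\ZZ$ whose closure contains its original value.

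Cut one of these surfaces along $\gamma$ and collapse the two boundary circles. The resulting foliation of the torus has closed leaves and leaf space $\RR/h\ZZ$. The two circles lie on distinct leaves, whose levels differ by the imaginary period of $\gamma^*$. The surface therefore consists of two horizontal cylinders.

Throughout our family the circumferences are constant, because the real periods are. They equal $a$ and $a+\ell$ for some $a>0$. The heights are $d$ and $h-d$, where $d$ takes every value in $(0,h)$. So for some member of the family the shorter cylinder occupies exactly the fraction $A$ of the area. Rescaling the vertical direction by a factor close to one restores unit area, and gives a point of $\mathbb T(\ell,a,A)$ close to $y$.
\end{proof}

\subsection{The classification}
The remaining cases are homogeneous.

\begin{proof}[Proof of Theorem \ref{A}]
If $q$ is horizontally periodic, it has one or two horizontal cylinders, and $U$ acts linearly on their twists \cite{SW}. This gives (1). If $q$ is a Veech surface, then $Gq$ is the quotient of $G$ by a lattice, so $Uq$ is periodic or dense in $Gq$. A periodic orbit is horizontally periodic, which gives (2).

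For (3), one inclusion holds because horizontal data are $U$-invariant. Propositions \ref{prop:none} and \ref{prop:one} give the other when $q$ has no horizontal saddle connection or exactly one. Suppose that it has exactly two.

If the hyperelliptic involution exchanges them, then $q$ is horizontally split into a cylinder and a slit torus $\RR^2/\Lambda$. The lattice $\Lambda$ has no horizontal vector, since $q$ is not horizontally periodic. Surfaces with the same horizontal data are specified by the shape of such a lattice and a twist. Consider the orbit of these parameters in $(\SL_2\RR/\SL_2\ZZ)\times\RR/\ZZ$. Its projection to the first factor is dense. By Ratner's theorem \cite{Rat}, its closure is the orbit of a subgroup of $G\times\RR$ that surjects onto both factors. Since $G$ is perfect, this subgroup is all of $G\times\RR$, and the orbit is dense.

Otherwise both saddle connections are symmetric, and they cross at the zero. Cutting along them leaves a one-holed torus whose boundary corners have angles $\pi,2\pi,\pi,2\pi$. This is a torus $\RR^2/\Lambda$ with a horizontal slit, and $q$ is recovered by gluing the two sides of the slit by an exchange of two intervals. Surfaces with the same horizontal data are specified by unimodular lattices with no horizontal vector. The $U$-orbit of any such lattice is dense in $\SL_2\RR/\SL_2\ZZ$, which completes the proof.
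\end{proof}

\section{Future work}

\para{Divergent directions}
We have not classified the orbit closures of non-recurrent surfaces in $\cH(1,1)$. Proposition \ref{prop:rate} applies to every proper closed invariant set, and its rate $e^{-2t}$ is the rate at which $g_{-t}$ contracts a tremor. This suggests that every non-dense orbit without horizontal saddle connections is a tremor of an eigenform. The argument of Section \ref{sec:none} does not prove this, because the thick part of the Teichm\"uller disk of an eigenform need not be connected.

\para{Maximal laminations}
Theorem \ref{C} reduces the study of non-dense earthquake orbits along maximal laminations in genus two to neighborhoods of the proper affine invariant submanifolds of $\cQ(1,1,1,1)$. In higher genus we know of no analogue of Construction \ref{con} for the principal stratum, and our argument would need another source of recurrence for the opposite horocycle flow.

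\begin{thebibliography}{EMWM06}

\bibitem[AGY06]{AGY} A.~Avila, S.~Gou\"ezel, and J.-C.~Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{104} (2006), 143--211.

\bibitem[BSW22]{BSW} M.~Bainbridge, J.~Smillie, and B.~Weiss, \emph{Horocycle dynamics: new invariants and eigenform loci in the stratum $\cH(1,1)$}, Mem. Amer. Math. Soc. \textbf{280} (2022).

\bibitem[Cal04]{Cal} K.~Calta, \emph{Veech surfaces and complete periodicity in genus two}, J. Amer. Math. Soc. \textbf{17} (2004), 871--908.

\bibitem[CF21]{CF1} A.~Calderon and J.~Farre, \emph{Shear-shape cocycles for measured laminations and ergodic theory of the earthquake flow}, arXiv:2102.13124.

\bibitem[CF24a]{CF2} A.~Calderon and J.~Farre, \emph{Continuity of the orthogeodesic foliation and ergodic theory of the earthquake flow}, arXiv:2401.12299.

\bibitem[CF24b]{CF3} A.~Calderon and J.~Farre, \emph{On Mirzakhani's twist torus conjecture}, arXiv:2405.12106.

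\bibitem[ChW22]{ChW} J.~Chaika and B.~Weiss, \emph{The horocycle flow on the moduli space of translation surfaces}, Proc. Int. Cong. Math. 2022, vol.~5, 3412--3430.

\bibitem[CK25]{CK} J.~Chaika and O.~Khalil, \emph{Veech surfaces and expanding twist tori on moduli spaces of abelian differentials}, preprint, 2025.

\bibitem[CKS21]{CKS} J.~Chaika, O.~Khalil, and J.~Smillie, \emph{On the space of ergodic measures for the horocycle flow on strata of Abelian differentials}, arXiv:2104.00554.

\bibitem[CSW20]{CSW} J.~Chaika, J.~Smillie, and B.~Weiss, \emph{Tremors and horocycle dynamics on the moduli space of translation surfaces}, arXiv:2004.04027.

\bibitem[CW10]{CW} K.~Calta and K.~Wortman, \emph{On unipotent flows in $\cH(1,1)$}, Ergodic Theory Dynam. Systems \textbf{30} (2010), 379--398.

\bibitem[DM93]{DM} S.~G.~Dani and G.~A.~Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, I.~M.~Gelfand Seminar, Adv. Soviet Math. \textbf{16} (1993), 91--137.

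\bibitem[EM18]{EM} A.~Eskin and M.~Mirzakhani, \emph{Invariant and stationary measures for the $\SL(2,\RR)$ action on moduli space}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{127} (2018), 95--324.

\bibitem[EMM15]{EMM} A.~Eskin, M.~Mirzakhani, and A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\SL(2,\RR)$ action on moduli space}, Ann. of Math. (2) \textbf{182} (2015), 673--721.

\bibitem[EMWM06]{EMW} A.~Eskin, J.~Marklof, and D.~Witte Morris, \emph{Unipotent flows on the space of branched covers of Veech surfaces}, Ergodic Theory Dynam. Systems \textbf{26} (2006), 129--162.

\bibitem[For02]{For1} G.~Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. (2) \textbf{155} (2002), 1--103.

\bibitem[For21]{For2} G.~Forni, \emph{Limits of geodesic push-forwards of horocycle invariant measures}, Ergodic Theory Dynam. Systems \textbf{41} (2021), 2782--2804.

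\bibitem[KZ03]{KZ} M.~Kontsevich and A.~Zorich, \emph{Connected components of the moduli spaces of Abelian differentials with prescribed singularities}, Invent. Math. \textbf{153} (2003), 631--678.

\bibitem[Mas80]{Mas} H.~Masur, \emph{Uniquely ergodic quadratic differentials}, Comment. Math. Helv. \textbf{55} (1980), 255--266.

\bibitem[McM07]{McM} C.~T.~McMullen, \emph{Dynamics of $\SL_2(\RR)$ over moduli space in genus two}, Ann. of Math. (2) \textbf{165} (2007), 397--456.

\bibitem[Mir08]{Mir} M.~Mirzakhani, \emph{Ergodic theory of the earthquake flow}, Int. Math. Res. Not. IMRN (2008), Art. ID rnm116.

\bibitem[M\"ol06]{Mol} M.~M\"oller, \emph{Variations of Hodge structures of a Teichm\"uller curve}, J. Amer. Math. Soc. \textbf{19} (2006), 327--344.

\bibitem[MW02]{MiW} Y.~N.~Minsky and B.~Weiss, \emph{Nondivergence of horocyclic flows on moduli space}, J. Reine Angew. Math. \textbf{552} (2002), 131--177.

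\bibitem[MWr17]{MWr} M.~Mirzakhani and A.~Wright, \emph{The boundary of an affine invariant submanifold}, Invent. Math. \textbf{209} (2017), 927--984.

\bibitem[Rat91]{Rat} M.~Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. \textbf{63} (1991), 235--280.

\bibitem[Rel26]{Rel} \emph{Orbit closures and invariant measures for the real Rel flow in genus two}, arXiv:2612.09559.

\bibitem[SW04]{SW} J.~Smillie and B.~Weiss, \emph{Minimal sets for flows on moduli space}, Israel J. Math. \textbf{142} (2004), 249--260.

\bibitem[Vor05]{Vor} Y.~Vorobets, \emph{Periodic geodesics on generic translation surfaces}, Algebraic and topological dynamics, Contemp. Math. \textbf{385} (2005), 205--258.

\end{thebibliography}

\end{document}
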